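\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{TheoremX}{Theorem}
\renewcommand{\theTheoremX}{\Alph{TheoremX}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
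\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Poincar\'e--Einstein fillings of compact homogeneous spaces:\\ a variational construction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Dirichlet problem at infinity for Einstein metrics when the boundary is a compact homogeneous space $G/H$, with no assumption on the isotropy representation. Apart from the known case of tori, we prove that every invariant metric is the conformal infinity of an invariant Einstein metric of one of two kinds. Either it is smooth and has two ends, which requires negative scalar curvature at infinity, or it closes conically on a single orbit of codimension at least three. Conical singularities cannot be avoided in general. We show that their links are Einstein and that they are removable when the link is a round sphere. This yields smooth fillings of generic products of spheres, and of generic invariant metrics of nonnegative scalar curvature on the Wallach spaces.
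\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $G$ be a compact connected Lie group, $H$ a closed subgroup and $N=G/H$, with $n=\dim N\geq3$ and base point $o=eH$. Fix an $\Ad(G)$-invariant inner product $Q$ on $\fg$ and put $\fm=\fh^\perp$. The set $\cM$ of $G$-invariant metrics on $N$ is identified with the set of $\Ad(H)$-invariant inner products on $\fm$. For a metric in $\cM$ we write $\lambda_1\leq\dots\leq\lambda_n$ for its eigenvalues relative to $Q$, $V=(\lambda_1\cdots\lambda_n)^{1/2}$ for its relative volume, $r$ for its Ricci endomorphism and $R$ for its scalar curvature. Along a curve $g_t$ in $\cM$ we set
\[
L=\tfrac12g_t^{-1}\dot g_t,\qquad h=\tr L=\dot V/V,\qquad |L|^2=\tr L^2 .
\]
Taking $|L|$ as the speed of the curve makes $\cM$ a complete Riemannian manifold. The metric $g=dt^2+g_t$ satisfies $\Ric_g=-ng$ if and only if
\begin{equation}\label{E}\tag{E}
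\dot L+hL=r+n,\qquad \dot h+|L|^2=n,\qquad \dv L=0,
\end{equation}
see \cite{EW}. The first two equations imply the constraint
\begin{equation}\label{C}\tag{C}
h^2-|L|^2=R+n(n-1).
\end{equation}
A solution defined for all large $t$ has \textbf{conformal infinity} $[\hat g]$ if, with $z=e^{-t}$, the metric $z^2g$ has a $C^2$ extension to $z=0$ which induces a multiple of $\hat g$ there. A complete conformally compact manifold with $\Ric=-ng$ is called a \textbf{Poincar\'e--Einstein filling} of its conformal infinity.

\subsection{Previous work on the Dirichlet problem at infinity}

The Dirichlet problem at infinity asks which conformal classes have a filling. It is the guiding question of Anderson's survey \cite{An}. Graham and Lee \cite{GL} solved it near the round sphere, and Gursky and Han \cite{GH} found obstructions when the filling manifold is prescribed. For classes of positive Yamabe type on $S^3$, see the recent preprints \cite{Lo,MWYZ}.

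To our knowledge, the problem has remained open even for homogeneous boundaries, outside special families. There are explicit fillings of Berger spheres and of certain circle bundles \cite{Pe,PP,Ma}, and of the left-invariant metrics on $S^3$ \cite{Hi}. G. Li \cite{Li1,Li2} treated homogeneous spheres by a continuity method within the class of nonpositively curved fillings. B\"ohm \cite{Bo1} and Chi \cite{Chi} constructed families of complete solutions by shooting from a singular orbit. As pointed out in \cite{Li2}, it is then difficult to tell which conformal classes are reached. Products of two spheres were analysed, partly numerically, in \cite{AUW}, where a singular solution appears at a critical ratio of the radii. For multiplicity-free isotropy representations, Buttsworth studied the boundary value problem on $[0,1]\times N$ and the blow-up rate at singular times \cite{Bu1,Bu2}.

\subsection{Two examples and the notion of conical closing}

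\begin{example}\label{ex1}
A flat torus is filled by the hyperbolic cusp $dt^2+e^{2t}\hat g$. It also has smooth fillings on $\R^2\times T^{n-1}$, see \cite[Example 2.3]{An}. We shall therefore exclude tori.
\end{example}

\begin{example}\label{ex2}
If $\Ric_{\hat g}=(n-1)\hat g$, then $dt^2+\sinh^2t\,\hat g$ is Einstein, with a cone point at $t=0$. For the Fubini--Study metric on $\mathbb{CP}^2$ no smooth substitute exists. Indeed $\mathbb{CP}^2$ is not a boundary, and a conformal infinity with a component of positive scalar curvature is connected \cite{WY,CG}.
\end{example}

A theorem covering all homogeneous spaces must therefore allow singularities. We use the following class.

\begin{definition}\label{def}
Let $K\supset H$ be a closed subgroup such that $K/H$ is connected and $k=\dim K/H\geq2$. Put $\fp=\fk\cap\fm$ and $\fq=\fk^\perp$. A metric $dt^2+g_t$ on $(0,\infty)\times N$ \textbf{closes conically on $G/K$} if there is $C>0$ such that
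\begin{equation}\label{model}
C^{-1}\big(t^2Q|_\fp\oplus Q|_\fq\big)\leq g_t\leq C\big(t^2Q|_\fp\oplus Q|_\fq\big),\qquad 0<t\leq1 .
\end{equation}
\end{definition}

The metric completion is then the bundle of cones $G\times_KC(K/H)$. It is obtained by adding the single orbit $G/K$, which has codimension $k+1\geq3$.

\subsection{Statement of the main results}

The first theorem gives existence for all invariant boundary metrics.

\begin{TheoremX}\label{A}
Assume $N$ is not a torus. For every $\hat g\in\cM$ there is a solution $g$ of \eqref{E} on $(0,\infty)\times N$ with conformal infinity $[\hat g]$, for which one of the following holds.
\begin{itemize}
\item[\rm(A1)] Setting $g_{-t}=g_t$ extends $g$ to a smooth Poincar\'e--Einstein metric on $\R\times N$. This can happen only if $R(\hat g)<0$.
\item[\rm(A2)] The metric $g$ closes conically on an orbit $G/K$.
\end{itemize}
\end{TheoremX}

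\begin{remark}
Suppose an element $a\in G$ of order two acts freely on $N$. Such an element exists whenever $H$ is trivial. In case (A1), the quotient by $(t,x)\mapsto(-t,ax)$ is then a smooth filling with connected conformal infinity $(N,[\hat g])$.
\end{remark}

The second theorem describes the metric near the added orbit. There we use the chart $(Y,y)\mapsto[\exp Y,y]$, with $Y$ near $0$ in $\fq$ and $y\in C(K/H)$. A \textbf{blow-up limit} is a limit of $t_\nu^{-2}g$, with $t_\nu\to0$, pulled back by the dilations $(Y,y)\mapsto(t_\nu Y,t_\nu y)$. Convergence is smooth on compact sets away from the singular orbit.

\begin{TheoremX}\label{B}
Let $g$ be a solution of \eqref{E} which closes conically on $G/K$.
\begin{itemize}
\item[\rm(B1)] The curvature of $g$ is $O(t^{-2})$. Every sequence $t_\nu\to0$ has a subsequence with a blow-up limit, and this limit is a product $\R^{n-k}\times C(K/H,g_F)$. The \textbf{link} $g_F$ is $K$-invariant and satisfies $\Ric_{g_F}=(k-1)g_F$.
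\item[\rm(B2)] If one link has constant curvature, the completion is a smooth Einstein orbifold. It is a smooth manifold if moreover $K/H$ is a sphere. In particular, a singular orbit which is not of orbifold type has codimension at least five.
\end{itemize}
\end{TheoremX}

\begin{remark}
The subgroup $K$ is produced by the construction and is not prescribed. We make no claim of uniqueness. In Theorem \ref{Cthm} we identify the possible $K$ for two families, and obtain smooth fillings of all their generic members.
\end{remark}

\subsection{Outline of the paper}

Section 2 constructs solutions by minimizing the Einstein--Hilbert action in each conformal class and then maximizing over the classes. This is the scheme defining the Yamabe invariant, see \cite{AB} for manifolds with boundary. Related uses of the action appear in \cite{DW,DKM,CS}. We pass from finite to infinite orbits by translating time to the crossing of a fixed level, as is done for action minimizing orbits in \cite[Section 4.2]{JYZ}.

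Section 3 proves Theorem \ref{A}. The subgroup $K$ is detected by bounded harmonic functions. The role of Lipschitz estimates across a singular set of zero capacity is familiar from Honda's work \cite{Ho}. Section 4 proves Theorem \ref{B}, and Section 5 treats the examples. The Appendix contains the curvature inequalities for invariant metrics that are used throughout.

\section{The max-min method}

We normalize $V(\hat g)=1$ and put $\cM_1=\{V=1\}$. Write
\[
g_t=\varrho^2x,\quad x\in\cM_1,\qquad dt=\varrho\,d\sigma,\qquad \phi=\varrho^{(n-1)/2}.
\]
A prime denotes $d/d\sigma$, and $L^\circ,r^\circ$ are the trace-free parts of $L,r$. Thus $|x'|=\varrho|L^\circ|$.

\subsection{Orbits of a truncated action}

For each integer $j\geq1$ choose a smooth function $\theta_j$ which is bounded above, with $\theta_j(s)\leq s$ for all $s$ and $\theta_j(s)=s$ for $s\leq j$. Put $R_j(\varrho^2x)=\varrho^{-2}\theta_j(R(x))$ and $\kappa=\frac{2(n+1)}{n-1}$, and define
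\[
J(\ell,x,\phi)=\int_0^\ell\Big(\frac{4n}{n-1}\phi'^2+\big(R_j(x)-|x'|^2\big)\phi^2+n(n-1)|\phi|^\kappa-\frac1j\Big)d\sigma .
\]
Without the truncation and the last term, this is the reduced action $\int V\big(h^2-|L|^2+R+n(n-1)\big)dt$.

\begin{proposition}\label{maxmin}
For all large $j$ there is a smooth curve $g_t$, $t\in[0,T]$, such that $L(0)=0$, $g_T=j^{4/(n-1)}\hat g$, $h>0$ on $(0,T]$, $\dv L=0$, and
\begin{gather}
\dot L^\circ+hL^\circ=\theta_j'(R(x))\,r^\circ,\qquad 2\dot h+h^2+|L|^2=R_j+n(n+1),\label{EL}\\
h^2-|L|^2=R_j+n(n-1)-j^{-1}\varrho^{-n-1}.\label{energy}
\end{gather}
\end{proposition}

\begin{proof}
\textit{Step 1: the minimum.} For $\ell>0$ and $x\in H^1([0,\ell],\cM_1)$ with $x(\ell)=\hat g$, let
\[
E(\ell,x)=\inf\{J(\ell,x,\phi):\phi\in H^1(0,\ell),\ \phi(\ell)=j\}.
\]
The coefficient of $\phi^2$ is integrable, $\kappa>2$, and $\|\phi\|_\infty^2\leq\eps\|\phi'\|_2^2+C_\eps\|\phi\|_2^2$. Hence $J$ is coercive in $\phi$ and has a nonnegative minimizer. It solves
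\begin{equation}\label{yam}
\frac{4n}{n-1}\phi''=\big(R_j(x)-|x'|^2\big)\phi+n(n+1)\phi^{\kappa-1},\qquad\phi'(0)=0 .
\end{equation}
A zero of $\phi$ would be a double zero, so $\phi>0$. Since $J$ is strictly convex as a function of $\phi^2$, this minimizer is the only positive solution of \eqref{yam} with $\phi(\ell)=j$. Multiplying \eqref{yam} by $\phi$ gives
\begin{equation}\label{value}
E(\ell,x)=\frac{4n}{n-1}\,j\,\phi'(\ell)-2n\int_0^\ell\phi^\kappa d\sigma-\frac\ell j .
\end{equation}

\textit{Step 2: the maximum.} For $j$ large and $\ell$ small we have $E(\ell,\hat g)>0$. Indeed, if $\phi\geq j/2$ everywhere, the integrand is positive. Otherwise $\int\phi'^2\geq j^2/(4\ell)$, while the other terms of the integrand are bounded below.

The test functions $\phi=j$ and $\phi=je^{\sigma-\ell}$ give
\[
E\leq C_j\ell,\qquad E\leq C_j-\frac\ell j-j^2\int_0^\ell e^{2(\sigma-\ell)}|x'|^2d\sigma .
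\]
So along a maximizing sequence $\ell$ stays in a compact subset of $(0,\infty)$ and $x$ is bounded in $H^1$. Reparametrize all curves by $[0,1]$. For fixed $\phi$, the functional $J$ is upper semicontinuous under convergence of $\ell$ and weak convergence of $x$. The same holds for the infimum $E$, so $E$ has a maximizer $(\ell,x)$. Let $\phi$ be the corresponding minimizer.

\textit{Step 3: the equations.} Let $(\ell_\eps,x_\eps)$ be a smooth variation with $x_\eps=\hat g$ at the right endpoint, and let $\phi_\eps$ be the positive minimizers. By coercivity and uniqueness $\phi_\eps\to\phi$ weakly in $H^1$. The minimum values converge, so the convergence is strong. Hence
\[
0\geq E(\ell_\eps,x_\eps)-E(\ell,x)\geq J(\ell_\eps,x_\eps,\phi_\eps)-J(\ell,x,\phi_\eps)=\eps\,\partial_\eps J(\ell_\eps,x_\eps,\phi)\big|_{\eps=0}+o(\eps).
\]
This holds for both signs of $\eps$, so $(\ell,x,\phi)$ is a critical point of $J$. It is therefore smooth, and $x'(0)=0$.

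Now return to the variable $t$. The first variation of $R$ is $-\langle\Ric,\delta g\rangle$, so the variation of $x$ gives the first equation in \eqref{EL}. The second is \eqref{yam}. The variation of $\ell$ says that the conserved energy is zero, which is \eqref{energy}.

The flow of a $G$-invariant vector field $X$ on $N$ acts isometrically on $\cM$ and preserves $V$ and $R$. By Noether's theorem $V\langle L,\mathcal L_Xg_t\rangle$ is constant, and it vanishes at $t=0$. Invariant vector fields are divergence free, so $(\dv L)(X)=-\frac12\langle L,\mathcal L_Xg_t\rangle=0$. As $\dv L$ is an invariant $1$-form, it vanishes.

\textit{Step 4: the sign of $h$.} By \eqref{value}, $\phi'(\ell)>0$. Suppose $\phi'(\sigma_0)=0$ with $0<\sigma_0<\ell$. By Step 1, $\phi|_{[\sigma_0,\ell]}$ is the minimizer for the curve $x|_{[\sigma_0,\ell]}$. By \eqref{value} this shorter curve has a larger value of $E$, a contradiction.
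\end{proof}

\subsection{A barrier for the mean curvature}

Along a smooth curve in $\cM$ the eigenvalues are locally Lipschitz. The functions $\mu_i=\frac12\frac d{dt}\log\lambda_i$ are almost everywhere the diagonal entries of $L$ in an orthonormal eigenbasis. Hence
\begin{equation}\label{mu}
\sum_i\mu_i=h,\qquad\sum_i\mu_i^2\leq|L|^2 .
\end{equation}
Put $w=(\lambda_1\lambda_2)^{1/4}$, so that $|\dot w|\leq w|L|/\sqrt2$.

\begin{lemma}\label{barrier}
There is $A>0$, depending only on $G,H,Q$, such that the curves of Proposition \ref{maxmin} satisfy
\begin{equation}\label{tame}
0\leq h\leq A(1+w^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{alg}, $R_j\leq R\leq C_0w^{-2}$. Let $\beta=h/(1+w^{-1})$. By \eqref{EL}, almost everywhere
\[
2(1+w^{-1})\dot\beta\leq2\dot h+\sqrt2\,h|L|\leq C_0w^{-2}+n(n+1)-\tfrac12h^2 .
\]
If $A^2>2\max\{C_0,n(n+1)\}$, the right side is negative wherever $\beta\geq A$. Since $\beta(0)=0$, we get $\beta\leq A$.
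\end{proof}

We call a solution \textbf{tame} if it satisfies \eqref{tame} on its whole maximal interval.

\subsection{Sending the boundary to infinity}

\begin{proposition}\label{limit}
There is a solution of \eqref{E} with conformal infinity $[\hat g]$ and maximal interval $(t_-,\infty)$, such that either $L$ vanishes at some time or the solution is tame. The first case is possible only if $R(\hat g)<0$.
\end{proposition}

\begin{proof}
Let
\[
\Omega=\{\varrho^2x:\ \varrho\geq\varrho_0,\ d(x,\hat g)\leq2A+1\}.
\]
On $\Omega$ we have $|r|\leq C\varrho^{-2}$, with $C$ independent of $\varrho_0$, and $R_j=R$ for large $j$. Take $\varrho_0\geq1$ so large that $\lambda_1\geq1$ and $|R|\leq1$ on $\Omega$. By \eqref{energy} and \eqref{tame}, the curves of Proposition \ref{maxmin} satisfy
\[
1\leq h\leq2A,\qquad|L|\leq2A
\]
while they are in $\Omega$. In particular they start outside $\Omega$, and for large $j$ they end inside it.

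Consider the maximal final segment lying in $\Omega$, and let $\varrho_1\geq\varrho_0$ be the value of $\varrho$ at its beginning. On this segment $dt\leq n\,d\varrho/\varrho$, and \eqref{EL} gives $\frac d{dt}|VL^\circ|\leq V|r^\circ|\leq C\varrho^{n-2}$. Integrating twice, we obtain
\begin{equation}\label{decay}
|L^\circ|\leq2A(\varrho_1/\varrho)^n+C_1\varrho^{-2},\qquad d(x,\hat g)\leq2A(\varrho_1/\varrho)^n+C_1\varrho^{-2},
\end{equation}
with $C_1$ independent of $\varrho_0$ and $j$. Fix $\varrho_0$ so that also $C_1\varrho_0^{-2}<1$. Then $d(x,\hat g)<2A+1$ on the whole segment, so $\varrho_1=\varrho_0$.

Translate time so that the segment begins at $t=0$. Its length tends to infinity with $j$, because $h\leq2A$. Along a subsequence the data $(g_0,L(0))$ converge. On any compact set, the system \eqref{EL} agrees for large $j$ with the untruncated system. Let $g_t$, $t\in(t_-,\infty)$, be the maximal solution of the untruncated system with the limiting data. It satisfies \eqref{C} and $\dv L=0$ for $t\geq0$, and hence for all $t$ by analyticity. So it solves \eqref{E}.

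We may assume that the initial times of the translated curves converge in $[-\infty,0]$. If their limit is larger than $t_-$, then $L$ vanishes there by continuous dependence. Otherwise \eqref{tame} passes to the limit on all of $(t_-,\infty)$.

It remains to examine $t\to\infty$. By \eqref{decay} and \eqref{C}, we have $x\to\hat g$ and
\begin{equation}\label{hinf}
h=n+\frac{R}{2(n-1)}+O(\varrho^{-4}).
\end{equation}
Thus $\bar g=e^{-2t}g_t$ converges to a positive multiple of $\hat g$. The matrix $\Sigma=e^{2t}(L-1)$ satisfies
\[
\dot\Sigma+(h-2)\Sigma=e^{2t}(r+n-h).
\]
The right side converges and $h-2\to n-2>0$. So $\Sigma$ converges and $\dot\Sigma\to0$. Since $\partial_z\bar g=-2z\bar g\Sigma$, the metric $z^2g=dz^2+\bar g$ is $C^2$ up to $z=0$.

Finally, suppose $L(t_0)=0$. From $\dot h\leq n-h^2/n$ we get $h\leq n\tanh(t-t_0)$ for $t\geq t_0$. Together with \eqref{hinf}, this forces $R(\hat g)<0$.
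\end{proof}

\section{Proof of Theorem \ref{A}}

Take the solution of Proposition \ref{limit}. If $L$ vanishes at some time, we call that time $0$. Uniqueness for \eqref{E} gives $g_{-t}=g_t$, which is (A1). For the rest of this section the solution is tame, and we prove (A2).

For functions of $t$ the Laplacian of $g$ is $\Delta f=\ddot f+h\dot f=V^{-1}(V\dot f)^{\textstyle\cdot}$. We use the curvature quantity $\cT\geq0$ defined in \eqref{T}. The notation $f_1\asymp f_2$ means that each is bounded by a constant multiple of the other.

\subsection{The singular time and first estimates}

\begin{lemma}
We have $t_->-\infty$.
\end{lemma}

\begin{proof}
Suppose the solution exists on $\R$. Then $\dot h\leq n-h^2/n$ gives $0\leq h\leq n$, so $\int_t^{t+1}|L|^2\leq2n$. By Lemma \ref{subh}, $\int_t^{t+1}\cT\leq C$. Since $N$ is not a torus, $\cT\geq c/\lambda_n$ by Lemma \ref{alg}. The oscillation of $\Phi=\frac12\log\lambda_n$ on unit intervals is bounded, so $\Phi$ is bounded below.

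On the other hand, Lemmas \ref{alg} and \ref{subh} give $(V\dot\Phi)^{\textstyle\cdot}\geq nV$. As $V$ is nondecreasing, the averages of $|V\dot\Phi|\leq V|L|$ over unit intervals stay bounded as $t\to-\infty$. Hence $\int_{-\infty}^0V<\infty$. It follows that $V\to0$ and $V\dot\Phi\to0$ at $-\infty$. Using $\dot V\leq nV$, we obtain
\[
V\dot\Phi\geq n\int_{-\infty}^tV\geq V .
\]
So $\dot\Phi\geq1$, and $\Phi\to-\infty$ as $t\to-\infty$, a contradiction.
\end{proof}

We now translate time so that $t_-=0$. The inequality $\dot h\leq n-h^2/n$ gives $h\leq n\coth t$. Integrating $(sh)^{\textstyle\cdot}=h+ns-s|L|^2$, we find
\begin{equation}\label{basic}
\int_t^1s|L|^2ds=-\log V(t)+O(1),\qquad0<t\leq1 .
\end{equation}
Put $\tau=\log(1/t)$ and $y_i=\int_t^1\mu_i\,ds=\frac12\log\big(\lambda_i(1)/\lambda_i(t)\big)$. By \eqref{mu}, \eqref{basic} and the Cauchy--Schwarz inequality,
\begin{equation}\label{key}
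\sum_iy_i^2\leq\tau\Big(\sum_iy_i+C\Big).
\end{equation}

\begin{lemma}\label{first}
For $0<t\leq1$ we have
\begin{enumerate}[(1)]
\item $\int_t^{2t}(|L|^2+\cT)\leq C/t$, and $g_s\asymp g_t$ for $s\in[t,2t]$;
\item $V\leq Ct^2$;
\item $\lambda_n\leq C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $h\geq0$, we have $\int_t^{2t}|L|^2\leq h(t)+nt\leq C/t$. So the length of $g_s$ on $[t,2t]$ is bounded. The estimate for $\cT$ follows from Lemma \ref{subh}, with a cutoff supported in $[t/2,4t]$.

(2) If $h$ were bounded near $0$, then $\int_0^1|L|^2<\infty$. The curve would stay in a compact subset of $\cM$, $L$ would be bounded by \eqref{C}, and the solution would extend. So $h$ is unbounded, and \eqref{tame} gives $\liminf_{t\to0}w=0$.

Fix $t$, put $b=\min\{w(t),1\}$, and choose $s<t$ with $w(s)=b/2$. By \eqref{tame},
\[
(\log2)^2\leq\Big(\int_s^t|L|\Big)^2\leq t\,\big(h(s)+n\big)\leq Ct/b .
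\]
Hence $w\leq Ct$ for small $t$. This means $y_1+y_2\geq2\tau-C$, and so $\sum y_i^2\geq2\tau^2-C\tau$ for large $\tau$. By \eqref{key}, $\sum y_i\geq2\tau-C$, which is (2).

(3) For $\Phi=\frac12\log\lambda_n$, the function $V\dot\Phi$ is nondecreasing. By (1) and (2), its average over $[t,2t]$ tends to zero as $t\to0$. So $\dot\Phi\geq0$.
\end{proof}

\subsection{Harmonic functions near the singular time}

Write $M_t=(0,t)\times N$, and let $s$ denote the first coordinate. In this subsection and the next, $t$ is small. By Lemma \ref{first}(2), the harmonic function $\int_s^tV^{-1}$ tends to infinity as $s\to0$. Subtracting small multiples of it gives the following maximum principle.

\smallskip
\noindent(MP) \textit{Let $\psi$ be continuous and bounded above on $(0,t]\times N$, and subharmonic where it is positive. If $\psi\leq0$ at $s=t$, then $\psi\leq0$.}

\begin{lemma}\label{grad}
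If $u$ is bounded, positive and harmonic on $M_t$, then $|\nabla u|\leq Cu/t$ on $M_{t/2}$, where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
The Cheng--Yau estimate \cite{CY} on balls of radius $s/2$ gives
\begin{equation}\label{CYe}
|\nabla u|\leq Cu/s\qquad\text{for }s\leq t/2 .
\end{equation}

We first show that $|\nabla u|$ is bounded. Let $\psi=|\nabla u|^{(n-1)/n}$. Bochner's formula and the refined Kato inequality $|\nabla^2u|^2\geq\frac{n+1}n|\nabla|\nabla u||^2$ give $\Delta\psi\geq-(n-1)\psi$ where $\psi>0$. Put
\[
\chi=\cos(\sqrt n\,s),\qquad\Xi=\chi\Big(1+\eps\int_s^t\frac1{V\chi^2}\Big).
\]
As $h\geq0$, we have $\Delta\chi\leq-n\chi$, and hence $\Delta\Xi\leq-n\Xi$. So $\psi/\Xi$ has no positive interior maximum. By \eqref{CYe}, $\psi=o(1/s)$. By Lemma \ref{first}(2), $\Xi\geq c\eps/s$ near $s=0$. Thus $\psi/\Xi\to0$ as $s\to0$, and its maximum over $s\leq t/2$ is attained at $s=t/2$. Letting $\eps\to0$, we see that $\psi$ is bounded.

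By (MP), $u$ is bounded below on $M_{t/2}$ by its minimum at $s=t/2$. So $|\nabla u|^2/u$ is bounded there. With $q=|\nabla u|^2/u^2$,
\[
\Delta\frac{|\nabla u|^2}u=\frac2u\Big|\nabla^2u-\frac{du\otimes du}u\Big|^2-2n\frac{|\nabla u|^2}u\geq2uq\Big(\frac q{n+1}-n\Big).
\]
Take $B=C'/t^2\geq n(n+1)$, with $C'$ so large that $q\leq B$ at $s=t/2$ by \eqref{CYe}. Then (MP) applies to $|\nabla u|^2/u-Bu$ and gives $q\leq B$.
\end{proof}

\subsection{The singular orbit and the volume}

Let $\cH$ be the set of functions which are bounded and harmonic on some $M_t$. It is $G$-invariant. By Lemma \ref{grad}, each $u\in\cH$ has bounded gradient near $s=0$. So there is a function $\bar u$ on $N$ with $u(s,\cdot)=\bar u+O(s)$.

For $X\in\fg$, the Killing field $X^*$ is bounded by Lemma \ref{first}(3). Hence $X^*u\in\cH$. It follows that $\bar u$ is smooth and
\begin{equation}\label{trace}
X^*u(s,\cdot)=X^*\bar u+O(s).
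\end{equation}
Define
\[
K'=\{a\in G:\ \bar u(bao)=\bar u(bo)\text{ for all }b\in G,\ u\in\cH\}.
\]
This is a closed subgroup containing $H$. Since $\cH$ is $G$-invariant, its Lie algebra is
\[
\fk=\{X\in\fg:\ X^*\bar u(o)=0\text{ for all }u\in\cH\}.
\]
Let $K$ be the product of $H$ and the identity component of $K'$. Then $K/H$ is connected, and each $\bar u$ descends to $G/K$. Put $k=\dim K/H$, $\fp=\fk\cap\fm$ and $\fq=\fk^\perp$.

Choose finitely many $u_a\in\cH$ with $\sum_a|X^*\bar u_a(o)|\geq|X_\fq|_Q$ for all $X$. The gradient bound and \eqref{trace} give, for small $t$,
\begin{equation}\label{lower}
|X_\fq|_Q\leq C|X|_{g_t}+Ct|X|_Q,\qquad X\in\fm .
\end{equation}
In particular $g_t\geq cQ$ on $\fq$. By the min-max principle and Lemma \ref{first}(3),
\begin{equation}\label{large}
\lambda_i\asymp1\qquad\text{for }i>k .
\end{equation}

\begin{lemma}\label{vol}
We have $k\geq2$, $V\asymp t^k$, and
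\begin{equation}\label{L2}
\int_0^1s\Big(\sum_{i\leq k}\big(\mu_i-\tfrac1s\big)^2+\sum_{i>k}\mu_i^2\Big)ds<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $d$ be the distance from the point $(2t,o)$, and put $\rho=7t/4$. Balls of radius less than $2t$ about this point are relatively compact, so the Laplacian and volume comparison theorems hold on them. Set
\[
\eta=(1-d^2/\rho^2)_+^m .
\]
On $M_t$ we have $d\geq4\rho/7$, and $\Delta d\leq C/d$ where $d\leq\rho$. Hence, for $m$ large depending only on $n$, the function $\eta$ is subharmonic on $M_t$ in the barrier sense. It vanishes for $s\leq t/4$.

Solve the Dirichlet problem on $[\eps,t]\times N$ with boundary values $\eta$, and let $\eps\to0$. This gives a positive harmonic function $u$ on $M_t$, with $\eta\leq u\leq1$ and with $u=\eta$ at $s=t$. The mean of $u(s,\cdot)$ over $N$ is a bounded harmonic function of $s$, so it is constant by (MP). We estimate this constant at both ends.

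At $s=t$ it is at most $C|D|/V(t)$, where $D=\{x:d(t,x)<\rho\}$ and $|D|$ is its $g_t$-volume. The set $[t,9t/8]\times D$ lies in the ball of radius $15t/8$, whose volume is at most $Ct^{n+1}$. As $V$ is nondecreasing, $|D|\leq Ct^n$.

For the other end, note that $u(t/2,o)\geq\eta(t/2,o)=(13/49)^m$. By Lemmas \ref{grad} and \ref{first}(3), it follows that $\bar u(\exp(X)o)\geq c$ whenever $|X|_Q\leq t$, with $c$ independent of $t$. Since $\bar u$ descends to $G/K$, its mean is at least $ct^{n-k}$.

Comparing the two bounds gives $V\leq Ct^k$. By \eqref{large} and Lemma \ref{first}(2), $k\geq1$. Put $Y=y_1+\dots+y_k$. By \eqref{large},
\[
Y=-\log V+O(1)\geq k\tau-C .
\]
By \eqref{key}, $Y^2/k\leq\tau(Y+C)$, so also $Y\leq k\tau+C$. Thus $V\asymp t^k$, and $k\geq2$ by Lemma \ref{first}(2). Finally, the integral in \eqref{L2} over $[t,1]$ is at most $\int_t^1s|L|^2-2Y+k\tau$, which is bounded by \eqref{basic}.
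\end{proof}

\subsection{Proof of \textbf{(A2)}}

We know that $\lambda_1\cdots\lambda_k\asymp t^{2k}$. It remains to prevent some of these eigenvalues from shrinking faster than the others.

\begin{lemma}\label{nocollapse}
We have $\lambda_1\geq ct^2$ for $0<t\leq1$.
\end{lemma}

\begin{proof}
Suppose $\lambda_1/t^2\to0$ along a sequence of times $t\to0$. After passing to a subsequence, there is $1\leq m<k$ such that $\lambda_m/\lambda_1$ is bounded and $\lambda_{m+1}/\lambda_m\to\infty$. By Lemma \ref{first}(1), these relations hold uniformly on $[t,2t]$.

Fix a smooth function $\zeta\geq0$, not identically zero, with support in $(1,2)$. Let $\Psi=\frac12\log(\lambda_1\cdots\lambda_m)$. By Lemma \ref{subh}, $\Delta\Psi\leq\sum_{i\leq m}(r_i+n)$, where the $r_i$ are the diagonal Ricci entries \eqref{ri}. By \eqref{L2}, both $\dot\Psi-m/s$ and $h-k/s$ tend to zero in $L^2([t,2t],s\,ds)$. An integration by parts therefore gives
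\begin{equation}\label{pos}
\liminf\ t\int\zeta(s/t)\sum_{i\leq m}r_i\,ds\ \geq\ m(k-1)\int\frac{\zeta(s)}{s^2}\,ds>0 .
\end{equation}

Let $I_s\subset\fm$ be the sum of the eigenspaces of $\lambda_1,\dots,\lambda_m$, and let $F$ be the function in Lemma \ref{cluster}. We have $F(I_s)\leq\lambda_m\cT$ and $\lambda_m=o(t^2)$. By Lemma \ref{first}(1), the minimum of $F(I_s)$ over $[t,2t]$ tends to zero.

For $s,s'\in[t,2t]$, a $Q$-unit vector $e\in I_s$ has $g_{s'}(e,e)\leq C\lambda_m$. So its distance from $I_{s'}$ is at most $C(\lambda_m/\lambda_{m+1})^{1/2}$, which tends to zero. Hence $F(I_s)\to0$ uniformly on $[t,2t]$.

Lemma \ref{cluster} now gives $\sum_{i\leq m}r_i\leq(\lambda_m/\lambda_{m+1})\cT$ on $[t,2t]$. By Lemma \ref{first}(1), this contradicts \eqref{pos}.
\end{proof}

By \eqref{lower} and Lemma \ref{nocollapse}, $|X_\fq|_Q+t|X|_Q\leq C|X|_{g_t}$. This is the lower bound in \eqref{model}. By Lemma \ref{vol} the two metrics in \eqref{model} have comparable determinants, so the upper bound follows. This proves (A2) and completes the proof of Theorem \ref{A}.\qed

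\section{Proof of Theorem \ref{B}}

Let $g$ be any solution satisfying \eqref{model}. On $(0,1]$ we have $h(1)-n\leq h\leq n\coth t$. So \eqref{basic} holds, and $\int_t^1s|L|^2=k\tau+O(1)$.

\subsection{Proof of \textbf{(B1)}}

Let $\delta_t:\fg\to\fg$ be the identity on $\fk$ and multiplication by $t$ on $\fq$. Put
\[
\tilde g_t=t^{-2}\delta_t^*g_t,\qquad[X,Y]_t=\delta_t^{-1}[\delta_tX,\delta_tY].
\]
By \eqref{model}, $\tilde g_t$ stays in a compact subset of $\cM$. Since $[\fk,\fk]\subset\fk$ and $[\fk,\fq]\subset\fq$, the bracket $[\ ,\ ]_t$ is polynomial in $t$. At $t=0$ it is the bracket of $\fk\ltimes\fq$, with $\fq$ abelian.

The connection and curvature of $t^{-2}g_t$ are rational functions of $\tilde g_t$ and $[\ ,\ ]_t$, with only $\det\tilde g_t$ in the denominators. So the curvature of $g_t$ is $O(t^{-2})$, and every invariant tensor $S$ on $(N,g_t)$ satisfies
\begin{equation}\label{invt}
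|\nabla S|\leq C|S|/t .
\end{equation}
By \eqref{C}, $|L|\leq C/t$. By \eqref{E}, $|\dot L|\leq C/t^2$. The Gauss, Codazzi and Riccati equations now show that the curvature of $g$ is $O(t^{-2})$.

Let $P$ and $P'$ be the $g_t$-orthogonal projections onto $\fp$ and $\fq$. Then
\[
\tr(LP)=\tfrac12\tfrac d{dt}\log\det g_t|_\fp,\qquad\tr(LP')=\tfrac12\tfrac d{dt}\log\det g_t|_\fq .
\]
By \eqref{model}, both $\Pi=P$ and $\Pi=1-P'$ satisfy $\int_t^1\tr(L\Pi)=k\tau+O(1)$. Expanding the square, we get
\begin{equation}\label{L2b}
\int_0^1s\,|L-\Pi/s|^2ds<\infty\qquad\text{for }\Pi=P\text{ and }\Pi=1-P' .
\end{equation}

Let $t_\nu\to0$. The curves $s\mapsto t_\nu^{-2}\delta_{t_\nu}^*g_{t_\nu s}$ solve the Einstein equations for the bracket $[\ ,\ ]_{t_\nu}$, with constant $-nt_\nu^2$. By the bounds above, a subsequence converges in $C^\infty_{\rm loc}(0,\infty)$. By \eqref{L2b}, the limit has $sL=P=1-P'$. So it has the form $s^2g_F\oplus g_B$ on $\fp\oplus\fq$. Its Ricci endomorphism for $[\ ,\ ]_0$ is $\dot L+hL=(k-1)P/s^2$, which vanishes on $\fq$.

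Diagonalize $g_F$ and $g_B$ relative to $Q$. Call the eigenvalues $x_i$ on $\fp$ and $x_j,x_l$ on $\fq$. We apply \eqref{ri} to $t^2g_F\oplus g_B$, multiply by $t^2$ and let $t\to0$. This computes the Ricci entries $r_l$ of the limit at $s=1$, and gives
\[
0=\sum_lx_lr_l=\frac14\sum_{i,j,l}a_{ijl}^2\,\frac{(x_l-x_j)(x_l^2-x_j^2)}{x_ix_jx_l}.
\]
So $a_{ijl}=0$ unless $x_j=x_l$. Thus $g_B$ is $\ad(\fk)$-invariant. It is also $\Ad(H)$-invariant and $K/H$ is connected, so it is $\Ad(K)$-invariant.

Under $(Y,a)\mapsto\exp(tY)a$, with $Y\in\fq$ and $a\in K$, the Maurer--Cartan form of $G$ pulls back to
\begin{equation}\label{MC}
\delta_t\big(\Ad_{a^{-1}}dY+a^{-1}da+O(t)\big).
\end{equation}
Hence the rescaled metrics converge in the chart to $g_B+ds^2+s^2g_F$. This limit is Ricci-flat, so $\Ric_{g_F}=(k-1)g_F$.\qed

\subsection{Proof of \textbf{(B2)}}

The links are the limit points of $\tilde g_t|_\fp$, so they form a connected set. By Tachibana's theorem \cite{Ta}, a compact Einstein manifold with positive curvature operator has constant curvature. So the links of constant curvature form an open and closed subset, and all links have constant curvature. All blow-up limits are then flat, and the Weyl tensor of $g$ satisfies $|W|=o(t^{-2})$.

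We lift the chart to the universal cover $S^k$ of $K/H$, so that $(Y,y)\in\R^{n-k}\times\R^{k+1}$.

\begin{lemma}
We have $|W|\leq Ct^{-3/2}$ for $0<t\leq1$.
\end{lemma}

\begin{proof}
Let $\omega=t^2|W|$, and suppose $\omega/\sqrt t$ is unbounded. Let $t_\eps$ maximize $\omega(t)/(\eps+\sqrt t)$ on $(0,1]$. The maxima tend to infinity as $\eps\to0$, so $t_\eps\to0$. Moreover
\[
\omega(st_\eps)\leq\omega(t_\eps)\max\{1,\sqrt s\}.
\]
Divide the Weyl tensor of $t_\eps^{-2}g$ by $\omega(t_\eps)$. On an Einstein manifold, $W$ is closed and coclosed as a $2$-form with values in $2$-forms, and it satisfies an equation $\Delta W={\rm Rm}*W$. By elliptic estimates, a subsequence converges to a tensor $\cW\neq0$ on the flat space $\R^{n-k}\times(\R^{k+1}\setminus0)$. This tensor is closed, coclosed, and symmetric in its two pairs of indices. It is independent of $Y$ by \eqref{MC}, and
\[
|\cW|\leq|y|^{-2}\max\{1,|y|^{1/2}\}.
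\]

The components of $\cW$ are harmonic functions of $y$. Expanding in spherical harmonics, we see that the bound allows only terms homogeneous of degree $-2$. For $k\geq4$ there are none. For $k=3$ we get $\cW=|y|^{-2}\cW_0$ with $\cW_0$ constant. Closedness gives $\xi\wedge\cW_0=0$ for every covector $\xi$ of $\R^4$, so $\cW_0=0$.

Let $k=2$. A closed and coclosed $1$-form on $\R^3\setminus0$ with coefficients homogeneous of degree $-2$ is a multiple of $d|y|^{-1}$. So a closed and coclosed $2$-form with such coefficients, independent of $Y$, is a constant combination of
\[
F_0=*_{\R^3}\,d|y|^{-1},\qquad F_a=d|y|^{-1}\wedge dY^a\quad(1\leq a\leq n-2).
\]
Thus $\cW=\sum_aF_a(y)\otimes\eta_a$ with constant $2$-forms $\eta_a$. The $F_a(y)$ are linearly independent. By the pair symmetry, each $\eta_a$ therefore lies in their span, for every $y$. The intersection of these spans over all $y$ is zero.

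In every case $\cW=0$, a contradiction.
\end{proof}

The Killing fields $X^*$ are Jacobi fields along the geodesic $t\mapsto(t,o)$, so $|\nabla_t^2X^*|\leq Ct^{-3/2}|X^*|$. By \eqref{model}, $|X^*|\leq Ct$ for $X\in\fp$ and $|X^*|\leq C$ for $X\in\fq$. Integration gives
\[
|\nabla_t(X^*/t)|\leq Ct^{-1/2}\quad(X\in\fp),\qquad|\nabla_tX^*|\leq Ct^{-1/2}\quad(X\in\fq).
\]
Hence $|\partial_t\tilde g_t|\leq Ct^{-1/2}$, and $\tilde g_t$ converges to a single limit $g_F\oplus g_B$.

Let $g^*=dt^2+(t^2g_F\oplus g_B)$. In the chart,
\[
g^*=g_B(\vartheta_\fq,\vartheta_\fq)+|dy+\vartheta_\fk\cdot y|^2,
\]
where $\vartheta$ is the pull-back of the Maurer--Cartan form by $Y\mapsto\exp Y$, and $\fk$ acts on $\R^{k+1}$ by skew-symmetric maps. So $g^*$ is smooth across $y=0$. By the last estimate and \eqref{invt},
\[
|g-g^*|\leq C|y|^{1/2},\qquad|\nabla^{g^*}(g-g^*)|\leq C|y|^{-1/2}.
\]
So the coefficients of $g$ belong to $C^{1/2}\cap W^{1,2}$.

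Such a metric has harmonic coordinates of class $C^{1,1/2}$ \cite[Chapter 3]{Tay}. They are of class $W^{2,2}$ by difference quotients. In these coordinates $g$ is still in $C^{1/2}\cap W^{1,2}$. Away from the singular orbit it solves
\[
\Delta_gg_{ab}=\mathcal Q_{ab}(g,\partial g)+2ng_{ab},
\]
with $\mathcal Q$ quadratic in $\partial g$. The singular orbit has codimension at least three, so it has zero capacity, and the system holds weakly across it. Continuous $W^{1,2}$ solutions of elliptic systems with quadratic growth are smooth \cite[Chapter VI]{Gi}. So $g$ is smooth in the lifted chart. The deck group of $S^k\to K/H$ acts by isometries, and (B2) follows. Its last assertion holds because Einstein metrics in dimensions two and three have constant curvature.\qed

\section{Smooth fillings in two model families}

We consider products of spheres and the Wallach spaces
\[
SU(3)/T^2,\qquad Sp(3)/Sp(1)^3,\qquad F_4/Spin(8).
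\]
On a Wallach space $\fm=\fm_1\oplus\fm_2\oplus\fm_3$, with inequivalent irreducible summands. We take $Q$ to be minus the Killing form, so that an invariant metric is a triple $(x_1,x_2,x_3)$ of positive numbers.

\begin{TheoremX}\label{Cthm}
The following conformal classes have smooth Poincar\'e--Einstein fillings.
\begin{itemize}
\item[\rm(C1)] Let $\hat g$ be a product of round spheres $S^{p_1},\dots,S^{p_m}$, with $m\geq1$ and $p_i\geq2$, and possibly a flat torus. Assume that the Einstein constants of the spheres are pairwise distinct. Then $[\hat g]$ has a filling in which one factor $S^{p_i}$ is replaced by $\R^{p_i+1}$.
\item[\rm(C2)] Let $\hat g=(x_1,x_2,x_3)$ be a metric on a Wallach space, with $R(\hat g)\geq0$ and pairwise distinct $x_i$. Then $[\hat g]$ has a filling on a vector bundle of rank $3$, $5$ or $9$ over $\mathbb{CP}^2$, $\mathbb{HP}^2$ or $\mathbb{OP}^2$ respectively.
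\end{itemize}
\end{TheoremX}

\begin{proof}
In both cases $R(\hat g)\geq0$, so (A2) holds. By (B1), $th\to k$ as $t\to0$.

\smallskip
\textit{Claim.} Suppose $\Delta u+cu=0$ on $(0,\infty)$, with $c$ continuous. If $t^2c\to c_0>0$ and $(u,t\dot u)\to0$ as $t\to0$, then $u\equiv0$.

\smallskip
In the variable $\log t$, the coefficients of the equation tend to those of $u''+(k-1)u'+c_0u=0$. This equation is asymptotically stable. So there is a positive definite quadratic form in $(u,t\dot u)$ which is nonincreasing for small $t$. It tends to zero as $t\to0$, so it vanishes. This proves the claim.

\smallskip
(C1) Take $G=\prod SO(p_i+1)\times T^d$ and $H=\prod SO(p_i)$. Then $g_t$ is the sum of a flat metric and $\sum f_i^2\gamma_i$, where $\gamma_i$ is the round metric with $\Ric=\gamma_i$. A link has positive Ricci curvature, so $K/H$ is a product of some of the spheres.

Suppose it contains the factors $i\neq j$. By (B1), $f_i^2/t^2$ and $f_j^2/t^2$ both tend to $1/(k-1)$. The function $u=\log(f_i/f_j)$ satisfies $\Delta u=f_i^{-2}-f_j^{-2}$. So the claim applies with $c_0=2(k-1)$, and $f_i\equiv f_j$. This contradicts the assumption on $\hat g$. Hence $K/H$ is a single round sphere, and (B2) applies.

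\smallskip
(C2) Any two summands generate $\fg$. So either $K=G$, or $\fk=\fh\oplus\fm_i$ and $K/H$ is a round $S^2$, $S^4$ or $S^8$. By (B2) it suffices to exclude $K=G$.

With $a=\frac16,\frac18,\frac19$ respectively, the Ricci eigenvalues satisfy
\[
r_1-r_2=\frac{(x_1-x_2)\big(2a(x_1+x_2)-x_3\big)}{2x_1x_2x_3}
\]
and its cyclic permutations, see \cite{AN}. Up to scale and order, the Einstein metrics are therefore $(1,1,1)$ and $(1,1,\frac1{2a}-1)$. Both have $x_1=x_2$ and $2a(x_1+x_2)<x_3$.

If $K=G$, the set of links is finite and connected, so $t^{-2}g_t$ converges to one of these metrics. After relabelling, $u=\frac12\log(x_1/x_2)$ satisfies $\Delta u=r_1-r_2$ and the hypotheses of the claim. So $x_1\equiv x_2$, which contradicts the assumption on $\hat g$.
\end{proof}

\section{Appendix}

\subsection{Ricci curvature of invariant metrics}

Given a metric in $\cM$, let $e_1,\dots,e_n$ be a $Q$-orthonormal eigenbasis for $\lambda_1\leq\dots\leq\lambda_n$. Let $z_\alpha$ be a $Q$-orthonormal basis of $\fh$. Put
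\[
a_{ijl}=Q([e_i,e_j],e_l),\qquad c_i=\sum_\alpha|[z_\alpha,e_i]|_Q^2 .
\]
The $a_{ijl}$ are totally skew-symmetric, and the Killing form $B$ satisfies $-B(e_i,e_i)=2c_i+\sum_{j,l}a_{ijl}^2$. The standard formula \cite[7.38]{Be} becomes
\begin{equation}\label{ri}
r_i:=\frac{\Ric(e_i,e_i)}{\lambda_i}=\frac{c_i}{\lambda_i}+\frac14\sum_{j,l}a_{ijl}^2\,\frac{\lambda_i^2-(\lambda_j-\lambda_l)^2}{\lambda_i\lambda_j\lambda_l}.
\end{equation}
Define
\begin{equation}\label{T}
\cT=\sum_i\frac{c_i}{\lambda_i}+\sum_{i<j<l}\frac{a_{ijl}^2}{\lambda_j}.
\end{equation}
The estimates below hold for every choice of eigenbasis.

\begin{lemma}\label{alg}
We have $r_n\geq0$, $\sum_i2^ir_i\geq\cT$ and $R\leq2\cT\leq C_0/\lambda_2$. If $N$ is not a torus, then $\cT\geq c/\lambda_n$. The constants depend only on $G,H,Q$.
\end{lemma}

\begin{proof}
Fix $i<j<l$, and write $x\leq y\leq z$ for the three eigenvalues and $a=a_{ijl}$. This triple contributes to $r_i,r_j,r_l$ the quantity $a^2/(2xyz)$ times, respectively,
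\[
(z-y+x)(x+y-z),\qquad(y-z+x)(z+y-x),\qquad(z-y+x)(z+y-x).
\]
The third product is at least $xz$, and it bounds the absolute values of the other two. So $r_n\geq0$. Since $2^l-2^j-2^i\geq2$, we also get $\sum2^ir_i\geq\cT$.

The three contributions add up to
\begin{equation}\label{three}
\frac{a^2}{2xyz}\big(2x(y+z)-x^2-(z-y)^2\big)\leq\frac{2a^2}y ,
\end{equation}
so $R\leq2\cT$. Eigenspaces are $\Ad(H)$-invariant, and $\fh$ annihilates any invariant line. So $c_1=0$ unless $\lambda_1=\lambda_2$, which gives $2\cT\leq C_0/\lambda_2$.

Finally, $\lambda_n\cT\geq\sum c_i+\sum_{i<j<l}a_{ijl}^2$. This number is independent of the basis. It vanishes only if $\fm$ is central, and then $N$ is a torus.
\end{proof}

The next lemma says that an almost abelian group of short directions carries little positive Ricci curvature. The phenomenon is known from the compactness theory of homogeneous Einstein metrics \cite{BWZ}, and \L ojasiewicz inequalities were used for related estimates by B\"ohm \cite{Bo2}.

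\begin{lemma}\label{cluster}
Let $1\leq m<n$. For an $m$-plane $I\subset\fm$ with $Q$-orthonormal basis $e_1,\dots,e_m$, put
\[
F(I)=\sum_{i\leq m}c_i+\sum_{i<j<l\leq m}a_{ijl}^2 .
\]
There is $\eps_0>0$, and for each $\Lambda$ there is $\Lambda'$, with the following property. Let $I$ be spanned by the first $m$ eigenvectors of a metric in $\cM$. If $\lambda_m\leq\Lambda\lambda_1$, $\lambda_{m+1}\geq\Lambda'\lambda_m$ and $F(I)\leq\eps_0$, then
\[
\sum_{i\leq m}r_i\leq\frac{\lambda_m}{\lambda_{m+1}}\,\cT .
\]
\end{lemma}

\begin{proof}
Take $\Lambda'\geq4$. Then $I$ is $\Ad(H)$-invariant, so $\sum_{i\leq m}c_i$ is a sum of eigenvalues of $-\sum_\alpha\ad(z_\alpha)^2$. It takes finitely many values, so it vanishes if $\eps_0$ is small.

The remaining part $F_1=\sum_{i<j<l\leq m}a_{ijl}^2$ is a real analytic function on the Grassmannian of $m$-planes in $\fm$. Put $O=\sum_{i<j\leq m<l}a_{ijl}^2$. Rotating $e_i$ towards $e_p$, with $i\leq m<p$, changes $F_1$ at the rate $2\sum_{j<l\leq m}a_{ijl}a_{pjl}$. So $|\nabla F_1|\leq C\sqrt{F_1O}$.

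\L ojasiewicz's gradient inequality \cite{Loj} states that, near each zero of $F_1$, we have $|\nabla F_1|\geq cF_1^\theta$ for some $\theta<1$. By compactness, $F_1\leq|\nabla F_1|$ where $F_1\leq\eps_0$, if $\eps_0$ is small. Hence $F_1\leq CO$.

We now sort the contributions to $\sum_{i\leq m}r_i$ by the number of indices of the triple that are at most $m$.
\begin{itemize}
\item Triples with three such indices contribute at most $2F_1/\lambda_1$ in total, by \eqref{three}.
\item A triple with two such indices contributes $-a^2(z-x-y)/(xy)\leq-a^2\lambda_{m+1}/(2\lambda_m^2)$.
\item A triple with one such index contributes at most $a^2x/(2yz)\leq(\lambda_m/\lambda_{m+1})\,a^2/y$.
\end{itemize}
Therefore
\[
\sum_{i\leq m}r_i\leq\Big(2C\Lambda-\frac{\Lambda'}2\Big)\frac O{\lambda_m}+\frac{\lambda_m}{\lambda_{m+1}}\,\cT ,
\]
and it suffices to take $\Lambda'\geq4C\Lambda$.
\end{proof}

\subsection{Subharmonic functions of the eigenvalues}

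Solutions of \eqref{E} are real analytic. By Rellich's theorem, their eigenvalues and a $Q$-orthonormal eigenbasis can be chosen analytic in $t$. After ordering, they are analytic away from isolated times. We use such a basis to define $r_i$ and $\cT$ along a solution.

\begin{lemma}\label{subh}
Along a solution of \eqref{E}, the functions $\Phi_m=\frac12\log(\lambda_m\cdots\lambda_n)$ satisfy
\[
\Delta\Phi_m\geq\sum_{i\geq m}(r_i+n)
\]
in the sense of distributions, with equality for $m=1$. Moreover, for every test function $\zeta\geq0$,
\[
\int\zeta\,\cT\,dt\leq C\int\big(|\dot\zeta|+\zeta|h|\big)|L|\,dt .
\]
\end{lemma}

\begin{proof}
Fix $t_0$, and let $U$ be the span of $e_m(t_0),\dots,e_n(t_0)$. Let $P$ be the $g_t$-orthogonal projection onto $U$, and put $f=\frac12\log\det_Q(g_t|_U)$. Then $f\leq\Phi_m$, with equality at $t_0$. Differentiation gives
\[
\dot f=\tr(PL),\qquad\ddot f=\tr(P\dot L)+2|(1-P)LP|^2 .
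\]
So $\Delta f\geq\tr P(r+n)$, which equals $\sum_{i\geq m}(r_i+n)$ at $t_0$. This proves the inequality wherever $\Phi_m$ is smooth. It also shows that $\dot\Phi_m$ can only jump upwards at the exceptional times. For $m=1$ we have $\Phi_1=\log V$, and equality is the trace of the first equation in \eqref{E}.

Now let $\Phi=2\Phi_1+\sum_{m\geq2}2^{m-1}\Phi_m$. By Lemma \ref{alg}, $\Delta\Phi\geq\sum2^ir_i\geq\cT$, and by \eqref{mu}, $|\dot\Phi|\leq C|L|$. Multiplying by $\zeta$ and integrating by parts gives the last estimate.
\end{proof}

\end{document}
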